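\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}

\title{Finite Time Collapse of Vacuum Cavities and Small Energy Blow-up for the 3D Compressible Navier--Stokes and Magnetohydrodynamic Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study viscous compressible flows with constant viscosities in a three-dimensional ball, under slip or no-slip boundary conditions. The pressure is isothermal or, more generally, linear at large densities. We give explicit inequalities on spherically symmetric initial data which force a vacuum cavity to collapse, and the density to become infinite, in finite time. They are satisfied by smooth data with bounded density, bounded $H^{1/2}$-norm of the velocity and arbitrarily small energy. It follows that, for every adiabatic exponent $\gamma>1$, the range $s>1/2$ in the known small energy theorems with velocity bounded in $H^s$ is optimal, the endpoint being excluded. The proof rests on maximum principles for the effective viscous flux and uses no self-similar profile.
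\end{abstract}

\textbf{Keywords:} compressible Navier--Stokes equations; magnetohydrodynamics; finite time blow-up; vacuum; small energy; slip boundary condition.

\textbf{AMS subject classifications:} 35Q30, 35B44, 76N10, 76W05

\section{Introduction}

Let $\Omega=\{x\in\mathbb R^3:|x|<L\}$. A viscous, electrically conducting barotropic fluid in $\Omega$ is described by the magnetohydrodynamic (MHD) system
\begin{equation}\label{mhd}
\begin{cases}
\rho_t+\div(\rho u)=0,\\
(\rho u)_t+\div(\rho u\otimes u)+\nabla P(\rho)=\mu\Delta u+(\mu+\lambda)\nabla\div u+\curl H\times H,\\
H_t-\curl(u\times H)=-\nu\curl\curl H,\qquad \div H=0,
\end{cases}
\end{equation}
for the density $\rho\ge0$, the velocity $u$ and the magnetic field $H$. The coefficients are constants with $\mu>0$, $2\mu+3\lambda\ge0$ and $\nu>0$. When $H=0$, \eqref{mhd} is the compressible Navier--Stokes system. We prescribe initial values $(\rho_0,u_0,H_0)$ and, with $n$ the outer normal, the slip conditions
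\begin{equation}\label{slip}
u\cdot n=H\cdot n=0,\qquad \curl u\times n=\curl H\times n=0\qquad\text{on }\partial\Omega .
\end{equation}
Except in Theorem \ref{th3}, the pressure satisfies, for some $c>0$,
\begin{equation}\label{press}
P\in C^1[0,\infty),\quad P(0)=0,\quad P'\ge0,\quad
\sup_{\rho\ge0}\big(|P(\rho)-c^2\rho|+|\rho P'(\rho)-P(\rho)|\big)<\infty .
\end{equation}
The main example is the isothermal law $P=c^2\rho$. Any nondecreasing $C^1$ law which equals $a\rho^\gamma$ up to a given density, and is affine with positive slope for large $\rho$, is also admissible.

Small energy is known to give global regularity even in the presence of vacuum and large oscillations. For $P=a\rho^\gamma$ with $\gamma>1$, this was discovered by Huang, Li and Xin \cite{hlx} in $\mathbb R^3$ and extended to MHD by Li, Xu and Zhang \cite{lxz}. Bounded domains with slip conditions were treated by Cai and Li \cite{cl} when $H=0$, and by Chen, Huang and Shi \cite{chs} for \eqref{mhd}--\eqref{slip}; see \cite{fl,xz} for later work. Let $\bar\rho$ be the mean value of $\rho_0$, and let
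\[
C_0\triangleq\int_\Omega\Big(\frac12\rho_0|u_0|^2+\rho_0\int_{\bar\rho}^{\rho_0}\frac{P(z)-P(\bar\rho)}{z^2}\,dz+\frac12|H_0|^2\Big)dx
\]
be the initial energy. The theorem of \cite{chs} concerns regular compatible data with
\begin{equation}\label{chs}
0\le\rho_0\le\hat\rho,\qquad \|u_0\|_{H^s}+\|H_0\|_{H^s}\le M,\qquad s\in(1/2,1],
\end{equation}
where $\hat\rho\ge\bar\rho+1$. If $C_0$ is below a threshold depending on $\bar\rho,\hat\rho,M,s$, the domain and the coefficients, then there is a global classical solution, and $\rho\le2\hat\rho$. It is suggested in \cite[Remark 1.4]{chs} that the assumption on the velocity may be optimal. Behind this lies the question whether small energy and bounded initial density are by themselves enough to prevent singularities.

Few singular solutions are known. The results of Xin \cite{xin} and Xin and Yan \cite{xy} in three dimensions concern non-isentropic flows without heat conduction. For barotropic flows with constant viscosities, Merle, Rapha\"el, Rodnianski and Szeftel \cite{mrrs} constructed smooth implosions for certain $\gamma>1$. Their work was extended in \cite{bcg,cgss,swwz}, and to degenerate viscosities in \cite{clz}. In these constructions the solution starts close to a self-similar Euler profile, finitely many unstable directions are tuned, and viscosity is a perturbation. On the other side, spherically symmetric weak solutions exist globally \cite{h92,jz}, and spherically symmetric strong solutions are global if the domain excludes the centre \cite{ck}.

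We show that a singularity can form through a different and more robust mechanism, the collapse of a vacuum cavity. This phenomenon is classical in fluid mechanics. Hunter \cite{hun} studied it for inviscid compressible liquids, and Zababakhin \cite{zab} found that in a viscous incompressible liquid it occurs above a critical Reynolds number. Those are free boundary problems. Here \eqref{mhd} holds in all of $\Omega$, as in \cite{hlx,cl,chs}. The cavity therefore carries a viscous stress, which opposes the collapse and becomes infinite as the radius tends to zero.

We now fix the notation. We write $r=|x|$, $f^-=\max\{-f,0\}$, and $\dot f=f_t+u\cdot\nabla f$ for the material derivative. The data are spherically symmetric,
\begin{equation}\label{data}
0\le\rho_0=\rho_0(r)\in W^{1,6}(\Omega),\qquad u_0=-v_0(r)\frac xr\in H^1_0(\Omega)\cap H^2(\Omega),\qquad H_0=0,
\end{equation}
and satisfy the compatibility condition
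\begin{equation}\label{comp}
-\mu\Delta u_0-(\mu+\lambda)\nabla\div u_0+\nabla P(\rho_0)=\rho_0^{1/2}g\qquad\text{for some }g\in L^2(\Omega).
\end{equation}
Such data generate a unique strong solution $(\rho,u,0)$ on a maximal interval $[0,T^*)$. It satisfies both \eqref{slip} and the no-slip condition $u|_{\partial\Omega}=0$; see Section \ref{se2}. Our main result is the following criterion.

\begin{theorem}\label{th1}
There is an absolute constant $\ve\in(0,1)$, and for each $P$ satisfying \eqref{press} there is a constant $V_*=V_*(\mu,\lambda,P,L)$, with the following property. Assume \eqref{data}--\eqref{comp}, and suppose that $\rho_0=0$ on $[0,R_0]$ and $\rho_0>0$ on $(R_0,L]$ for some $R_0\in(0,L/2]$. Set $V_0\triangleq v_0(R_0)$, and assume that
\begin{align}
&V_0\ge V_*,\qquad V_0\int_{R_0}^{(1+\ve)R_0}\rho_0\,dr\ge\frac{2\mu+\lambda}{\ve},\label{h1}\\
&\div u_0\le\ve\frac{V_0}{R_0}\qquad\text{in }\Omega,\label{h2}\\
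&\partial_r\big((2\mu+\lambda)\div u_0-P(\rho_0)\big)\le\ve\rho_0\frac{V_0^2}{R_0}\qquad\text{for a.e. }r\in(R_0,(1+\ve)R_0).\label{h3}
\end{align}
Then $T^*\le2R_0/V_0$. The radius $R(t)$ of the cavity $\{\rho(\cdot,t)=0\}$ satisfies $R'\le-V_0/2$, and
\begin{equation}\label{blow}
\lim_{t\to T^*}R(t)=0,\qquad \liminf_{t\to T^*}\Big(R(t)\max_{|x|\le2R(t)}\rho(x,t)\Big)\ge\frac{2\mu+\lambda}{c}.
\end{equation}
In particular, $\|\rho(\cdot,t)\|_{L^\infty}\to\infty$ as $t\to T^*$.
\end{theorem}

These hypotheses can be met by a perturbation of any smooth symmetric state, at an arbitrarily small cost in energy.

\begin{theorem}\label{th2}
Let $P\in C^\infty[0,\infty)$ satisfy \eqref{press}. Let $(\rho^*,u^*)\in C^\infty(\overline\Omega)$ be spherically symmetric, with $\rho^*>0$ in $\overline\Omega$ and $u^*=0$ on $\partial\Omega$. There is a constant $C$ such that for all small $R>0$ one can find $(\rho_0^R,u_0^R)\in C^\infty(\overline\Omega)$, satisfying \eqref{data}--\eqref{comp} and equal to $(\rho^*,u^*)$ for $|x|\ge CR$, with
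\begin{equation}\label{small}
0\le\rho_0^R\le\rho^*,\qquad \|u_0^R-u^*\|_{H^s}\le CR^{1/2-s}\quad(0\le s\le1/2),
\end{equation}
whose solution blows up in the sense of \eqref{blow} at a time $T^*\le CR^2$. If $\rho^*$ is constant and $u^*=0$, then $C_0\le CR$.
\end{theorem}

Since \eqref{press} restricts only the behaviour of $P$ at infinity, we also obtain the optimality of \eqref{chs} for the pure power law.

\begin{theorem}\label{th3}
Let $P=a\rho^\gamma$ with $a>0$ and $\gamma>1$, and let $\bar\rho>0$. There are a constant $M$ and, for small $R>0$, data satisfying \eqref{data}--\eqref{comp}, with $\rho_0^R,P(\rho_0^R),u_0^R\in C^\infty(\overline\Omega)$ and mean density $\bar\rho$, such that
\[
0\le\rho_0^R\le\bar\rho+1,\qquad \|u_0^R\|_{H^{1/2}}\le M,\qquad C_0\le MR,
\]
and such that the strong solutions satisfy $\|\rho^R(\cdot,t_R)\|_{L^\infty}\to\infty$ as $R\to0$, for some times $t_R\le MR^2$. Hence the small energy theorems of \cite{cl,chs} are false for every $s\in[0,1/2]$, even if the bound $2\hat\rho$ is replaced by any other constant.
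\end{theorem}

\begin{remark}
Condition \eqref{h1} says that a thin shell around the cavity has large Mach and Reynolds numbers. Condition \eqref{h3} limits the initial deceleration of this shell, and \eqref{h2} excludes rapid expansion. All three are inequalities, so no tuning of the data is involved, and the flow outside the shell is otherwise arbitrary. To our knowledge, Theorems \ref{th1} and \ref{th2} give the first explicit criterion of this kind, and the first blow-up from smooth data with bounded density and small energy, for three-dimensional barotropic flows with constant viscosities.
\end{remark}

\begin{remark}
The classical solutions of \cite{cl,chs} are strong solutions, so none of them exists on $[0,T^*]$ for our data. Under \eqref{chs} and small energy, vacuum makes $\nabla\rho$ grow exponentially as $t\to\infty$ \cite[Theorem 1.2]{chs}. Theorem \ref{th2} shows that at $s=1/2$ vacuum can make $\rho$ itself infinite in finite time.
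\end{remark}

\begin{remark}
For $P=a\rho^\gamma$ with $\gamma>1$, Theorem \ref{th3} gives unlimited amplification of the density along a family of solutions. We do not prove that a single solution of this family blows up. The obstruction is the term $-(\gamma-1)P^2$ which then appears in \eqref{S} below.
\end{remark}

Let us explain the proof for $P=\rho$ and $2\mu+\lambda=1$. Write $u=-kx$ and $G=P-\div u$. Up to sign and an additive constant, $G$ is the effective viscous flux \cite{h95}. In the cavity $G=3k$, and the edge of the cavity does not slow down as long as $G$ does not decrease outwards there. Now $G$ solves a parabolic equation in which the pressure enters the source only through $P(4k-G)$. This term is nonnegative when $G=3k>0$, however large the density is. The margin $4>3$ is a three-dimensional effect: in the plane the term is $P(2k-G)$, and $G=2k$ in the cavity.

The difficulty is to localize this observation to the shrinking shell without any upper bound for the solution. We first prove lower bounds for $G$ and for its averages over balls, valid in the whole domain, using barriers built from moments of the density. They provide the boundary condition on the outer side of the shell. Inside the shell we compare $G$ with its own average. The combination we use has a radial derivative divisible by $\rho$, so its equation contains no derivative of the density and is insensitive to the vacuum edge. Maximum principles for the effective flux were used in one dimension by Constantin, Drivas, Nguyen and Pasqualotto \cite{cdnp} to prove regularity. The average of $G$ is a radial form of the modified velocity used by Sun, Wang and Zhang \cite{swz}.

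Section \ref{se2} contains the equations in radial form. The one-sided estimates are proved in Section \ref{se3}. In Section \ref{se4} we show that the solution stays strong as long as the cavity is open. The theorems are proved in Section \ref{se5}, and two auxiliary lemmas are collected in Appendix \ref{app}.

\section{Preliminaries}\label{se2}

Let $(\rho,u)$ be the strong solution of the no-slip Navier--Stokes problem given by Lemma \ref{local}. By uniqueness it is spherically symmetric, $u=-v(r,t)x/r$. Hence $\curl u=0$, and $(\rho,u,0)$ solves \eqref{mhd}--\eqref{slip}. It is the only strong solution of that problem. Indeed, $H_0=0$ forces $H=0$, and the usual $L^2$ uniqueness argument applies under \eqref{slip} because $\|\nabla u\|_{L^2}\le C(\|\div u\|_{L^2}+\|\curl u\|_{L^2})$ in the ball.

Replacing $(t,u,\rho,P)$ by $\big(ct,\,u/c,\,c\rho/(2\mu+\lambda),\,P/(c(2\mu+\lambda))\big)$ changes only the value of $V_*$ in \eqref{h1}--\eqref{h3}. Until the end of the proof of Theorem \ref{th1} we may therefore assume that
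\begin{equation}\label{norm}
2\mu+\lambda=c=1,\qquad |P-\rho|\le K,\qquad |h|\le K,\quad\text{where }h\triangleq\rho P'(\rho)-P(\rho).
\end{equation}
In the isothermal case $K=0$. We introduce
\[
G\triangleq P-\div u,\qquad k\triangleq\frac vr,\qquad \alpha\triangleq\dot v,\qquad m\triangleq\int_0^r\rho s^2ds,\qquad W\triangleq\int_0^rGs^2ds,
\]
and the normalized averages
\[
d\triangleq\frac m{r^3},\qquad p\triangleq\frac1{r^3}\int_0^rPs^2ds,\qquad \kappa\triangleq\frac W{r^3}.
\]
The momentum equation and the identity $\div u=-r^{-2}(r^2v)_r$ give
\begin{equation}\label{basic}
G_r=\rho\alpha,\qquad r\kappa_r=G-3\kappa,\qquad k=\kappa-p,\qquad p\ge0,\qquad |p-d|\le K .
\end{equation}
For radial functions $\dot f=f_t-vf_r$, and conservation of mass yields
\begin{equation}\label{trans}
\dot r=-kr,\qquad \dot m=0,\qquad \Big(\int_0^rf\rho s^2ds\Big)^{\displaystyle\cdot}=\int_0^r\dot f\rho s^2ds .
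\end{equation}

Fix $T<T^*$. Since $\nabla u\in L^2(0,T;L^\infty)$, the flow is bi-Lipschitz. Thus $\rho(\cdot,t)$ vanishes exactly on an interval $[0,R(t)]$, where $R$ is a particle path with $\min_{[0,T]}R>0$. Put
\[
V(t)\triangleq v(R(t),t)=-R'(t),\qquad k_0(t)\triangleq V(t)/R(t).
\]
By \eqref{basic}, $G$ is independent of $r$ in the cavity, so that
\begin{equation}\label{core}
G=3k_0,\qquad k=\kappa=k_0\qquad\text{for }r\le R(t).
\end{equation}
The solution is thus explicit near the origin, while away from the origin one-dimensional Sobolev embeddings apply. As functions of $(r,t)\in[0,L]\times[0,T]$, the quantities $\rho,G,k,\kappa,v_r$ are continuous, $G$ and $\kappa$ belong to $H^1$, and $\alpha\in L^2(0,T;H^1_0(0,L))$. Moreover, $V$ is absolutely continuous with $V'=\alpha(R(t),t)$. This regularity justifies the computations below, which hold almost everywhere.

\begin{lemma}\label{lem-eq}
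We have
\begin{align}
&\dot G=r^{-2}(r^2\alpha)_r+S,\qquad S\triangleq(G-2k)^2+2k^2+P(4k-G)+h(G-P),\label{S}\\
&\dot W=r^2\alpha-2k^2r^3+r^3E,\label{W}\\
&\rho\dot\kappa=r^{-4}(r^4\kappa_r)_r+\rho\big(k(\kappa+2p)+E\big),\label{kap}
\end{align}
where $E\triangleq r^{-3}\int_0^rh(G-P)s^2ds$ satisfies
\begin{equation}\label{E}
|E|\le K\Big(\kappa+p+\sup_{[0,r]}G^-\Big).
\end{equation}
\end{lemma}

\begin{proof}
The eigenvalues of $\nabla u$ are $-k$, $-k$ and $P-G+2k$. Hence
\[
(\div u)^{\displaystyle\cdot}=-r^{-2}(r^2\alpha)_r-(P-G+2k)^2-2k^2,\qquad \dot P=-(P+h)(P-G),
\]
which gives \eqref{S}. Next, $W=r^2v+r^3p$, and
\[
(r^3p)^{\displaystyle\cdot}=\int_0^r(\dot P+P\div u)s^2ds=r^3E .
\]
This proves \eqref{W}, and hence $\dot\kappa=\alpha/r+k(\kappa+2p)+E$. Since $(r^4\kappa_r)_r=(r^3G-3W)_r=r^3\rho\alpha$, we obtain \eqref{kap}. Finally, \eqref{E} follows from $|G|=G+2G^-$.
\end{proof}

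\section{A priori estimates (I): one-sided estimates}\label{se3}

In this section the data satisfy the hypotheses of Theorem \ref{th1}. We first fix a small absolute constant $\delta>0$, then an absolute constant $\ve>0$ which is small compared with $\delta$, and we take
\begin{equation}\label{Vstar}
V_*\triangleq\ve^{-2}(1+KL).
\end{equation}
The letter $C$ denotes numerical constants independent of $\delta$ and $\ve$. The constants $C_T$ may depend on the solution on $[0,T]$. They occur only in Gronwall inequalities with zero initial value.

The barriers in the whole domain are built from
\[
\Lambda(t)\triangleq\frac{32}{R^2},\qquad b(t)\triangleq\frac{\ve V_0}{R},\qquad I\triangleq\int_0^r\rho s\,ds,\qquad \Gamma\triangleq\Lambda I+b .
\]
Note that $\Lambda'=2k_0\Lambda$ and $b'=k_0b$. To describe the shell, we set
\begin{equation}\label{psi}
y\triangleq\frac m{4r^2}+y_1,\qquad y_1\triangleq\delta V_0\Big(\frac r{R_0}\Big)^{1/2},\qquad \psi\triangleq\int_0^r\rho y\,ds,\qquad D(t)\triangleq(1+\delta)R^3 .
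\end{equation}
The \emph{shell} is the interval $[R(t),r_1(t)]$, where $r_1(t)\triangleq\max\{r\le L:\psi(r,t)\le2\}$. Since $\psi$ is strictly increasing on $[R,L]$, the function $r_1$ is continuous.

\begin{proposition}\label{pr}
Let $T<T^*$, and suppose that on $[0,T]$
\begin{equation}\label{key1}
\begin{cases}
V\ge V_0/2,\qquad G\ge-32\Gamma\ \text{ on }[0,L],\\
r_1^3\le(1+\delta)R^3,\qquad \kappa\ge(1-\delta)k_0\ \text{ on }[R,r_1].
\end{cases}
\end{equation}
Then on $[0,T]$
\begin{equation}\label{key2}
\begin{cases}
V\ge 3V_0/4,\qquad G\ge-16\Gamma\ \text{ on }[0,L],\\
r_1^3\le(1+\delta/2)R^3,\qquad \kappa\ge(1-\delta/2)k_0\ \text{ on }[R,r_1].
\end{cases}
\end{equation}
\end{proposition}

\begin{proof}
Combine Lemmas \ref{lem-G} and \ref{lem-thin} below.
\end{proof}

The central quantity in the shell is
\begin{equation}\label{Theta}
\Theta\triangleq ZG-3\phi W,\qquad\text{where }\ \phi\triangleq1-\psi,\quad Z\triangleq\phi r^3+\psi D=r^3+\psi(D-r^3).
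\end{equation}
It vanishes in the cavity by \eqref{core}. We begin with the initial time.

\begin{lemma}\label{lem-0}
At $t=0$, the bounds \eqref{key2} hold, $G\ge-b$ on $[0,L]$, and $\Theta\ge0$ in the shell.
\end{lemma}

\begin{proof}
Condition \eqref{h2} gives $G\ge-b$. For $r\ge R_0$ we have $y\ge\delta V_0$, so \eqref{h1} gives $\psi((1+\ve)R_0)\ge\delta/\ve>2$. Thus $r_1<(1+\ve)R_0$. In the shell, \eqref{h3} yields $G_r\ge-\ve\rho V_0k_0\ge-k_0\psi_r/2$. Integrating from $R_0$, we obtain
\[
G\ge2k_0,\qquad r^4\kappa_r=r^3G-3W=\int_{R_0}^rs^3G_s\,ds\ge-\tfrac12r^3k_0\psi .
\]
In particular $\kappa\ge(1-\ve)k_0$. If $\phi\ge0$, then
\[
\Theta=\phi(r^3G-3W)+\psi DG\ge\psi k_0\big(2D-\tfrac12r^3\big)\ge0 .
\]
If $\phi<0$, then $\Theta>0$ because $Z$, $G$ and $W$ are positive.
\end{proof}

For the rest of this section we assume \eqref{key1}. Then $R\le R_0$, and \eqref{Vstar} gives
\begin{equation}\label{sizes}
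K+\frac1R\le\frac{1+KL}R\le\ve b,\qquad b\le2\ve k_0 .
\end{equation}
Since $d\le I/R^2$, we also have $p\le d+K\le\Gamma$.

\begin{lemma}\label{lem-k}
On $[0,L]\times[0,T]$ we have $\kappa\ge-\Gamma$, and consequently $k\ge-2\Gamma$.
\end{lemma}

\begin{proof}
Let $A\triangleq r^{-3}\int_0^r\rho s^4ds$ and $B\triangleq I-A$. Then
\[
0\le B\le I,\qquad rB_r=3A,\qquad r^{-4}(r^4B_r)_r=3\rho .
\]
It suffices to prove that $f\triangleq\kappa+\Lambda B+b\ge0$. This holds at $t=0$ by Lemma \ref{lem-0}. It also holds at $r=L$, where $\kappa=p\ge0$. By \eqref{kap},
\begin{equation}\label{f1}
\rho\dot f=r^{-4}(r^4f_r)_r+\rho\sigma,\qquad
\sigma\triangleq k(\kappa+2p)+E+\Lambda\dot B+k_0(2\Lambda B+b)-3\Lambda .
\end{equation}
Put $\mathcal E(t)\triangleq\int_0^L(f^-)^2\rho r^4dr$. We claim that, at points with $r>R$ and $f<0$,
\begin{equation}\label{claim}
\sigma\ge-C_T\big(f^-+\mathcal E^{1/2}\big).
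\end{equation}

Fix such a point. By \eqref{trans},
\[
\dot B=kB+\int_0^r\big(k(s)-k(r)\big)\,d\pi(s),\qquad d\pi\triangleq\rho\Big(s+\frac{2s^4}{r^3}\Big)ds .
\]
Since $k=f-\Lambda B-b-p$ and $f(r)<0$,
\[
k(s)-k(r)\ge-f^-(s)+\Lambda\big(B(r)-B(s)\big)+d(r)-d(s)-2K .
\]
We use $dI\le d\pi\le3\,dI$, and $\pi([0,r])\ge2m/r$, which follows from $1+2z^3\ge2z$ on $[0,1]$. First,
\[
\int_0^r\big(B(r)-B(s)\big)d\pi\ge J\triangleq\int_0^rI\,dB\ge\frac{B^2}2 .
\]
Next, $m(s)/s\le I(s)$ and $m(s)/s^3\le A(s)/R^2$, so that
\[
\int_0^rd(s)\,d\pi\le3\int_0^r\frac{m\,m_s}{s^4}ds=\frac{3m^2}{2r^4}+6\int_0^r\frac{m^2}{s^5}ds\le\frac32d^2r^2+\frac{2J}{R^2}.
\]
Since $d(r)\,\pi([0,r])\ge2d^2r^2$, these estimates give
\begin{equation}\label{Bdot}
\Lambda\dot B\ge k\Lambda B+\frac12\Lambda d^2r^2+\frac14\Lambda^2B^2-6K\Lambda I-C_T\mathcal E^{1/2}.
\end{equation}
On the other hand,
\begin{align*}
k(\kappa+2p)+k\Lambda B&=(f-\Lambda B-b-p)(f-b+2p)\\
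&\ge-2p\Lambda B-\tfrac94p^2-C_Tf^-\\
&\ge-\tfrac14\Lambda^2B^2-14d^2-14K^2-C_Tf^- .
\end{align*}
As $\kappa<0$ at our point, \eqref{E} and \eqref{key1} give $|E|\le33K\Gamma$. Moreover, $14d^2\le\frac7{16}\Lambda d^2r^2$ and $I\le B+dr^2$. Inserting these bounds and \eqref{Bdot} into \eqref{f1}, we find
\begin{align*}
\sigma+C_T(f^-+\mathcal E^{1/2})
&\ge\tfrac1{16}\Lambda d^2r^2-CK\Lambda dr^2+(k_0-CK)(\Lambda B+b)-3\Lambda\\
&\ge(k_0-CK)(\Lambda B+b)-C\Lambda(1+K^2L^2).
\end{align*}
By \eqref{sizes}, $K\le2\ve^2k_0$ and $\Lambda(1+K^2L^2)\le64\ve^3k_0b$. This proves \eqref{claim}.

Multiplying \eqref{f1} by $-r^4f^-$ and integrating over $(0,L)$, we obtain
\[
\frac12\mathcal E'+\int_0^Lr^4|(f^-)_r|^2dr\le C_T\mathcal E .
\]
Hence $\mathcal E=0$ and $(f^-)_r=0$. Since $f^-=0$ at $r=L$, it follows that $f\ge0$.
\end{proof}

\begin{lemma}\label{lem-G}
On $[0,L]\times[0,T]$ we have $G\ge-16\Gamma$.
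\end{lemma}

\begin{proof}
Let $f\triangleq G+16\Gamma$ and $\cA\triangleq\alpha+16\Lambda r$. Then $f(\cdot,0)\ge0$ and $\cA(L,t)>0$. By \eqref{basic} and \eqref{S},
\[
f_r=\rho\cA,\qquad \dot f=r^{-2}(r^2\cA)_r+\sigma,\qquad
\sigma\triangleq S+16\big(\Lambda\dot I+2k_0\Lambda I+k_0b-3\Lambda\big).
\]
Since $\Gamma$ is nondecreasing in $r$, Lemma \ref{lem-k} gives $\Lambda\dot I=\Lambda\int_0^rk\rho s\,ds\ge-2\Gamma^2$. By \eqref{sizes}, $k_0b\ge3\Lambda$ and $K\le\Gamma$. If $G$ is replaced by $-16\Gamma$ in the formula for $S$, the result is at least
\[
(12\Gamma)^2+P(8\Gamma-K)-16K\Gamma\ge128\Gamma^2 .
\]
This replacement changes $S$ by at most $C_T|f|$. Hence $\sigma\ge-C_Tf^-$ where $f<0$. Lemma \ref{max}, with $g=f^-$ and $\omega=r^2$, gives $f\ge0$.
\end{proof}

We record what is now known in the shell. There $m^2/(8r^4)\le\psi\le2$, so that $m\le4r^2$, $d\le4/R$ and $I\le5R$. By \eqref{key1}, \eqref{sizes} and Lemma \ref{lem-G},
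\begin{equation}\label{shell}
d,\,p,\,K\le\ve k_0,\qquad k\ge(1-\delta)\kappa\ge(1-2\delta)k_0,\qquad G\ge-k_0,\qquad r^3\le Z\le(1+2\delta)r^3 .
\end{equation}
Since $y_1/r=\delta V_0(rR_0)^{-1/2}$, we also have
\begin{equation}\label{y1}
K/\ve\le y_1/r\le2\delta k_0 .
\end{equation}
Finally, $y/r^2$ is the sum of $mr^{-4}/4$ and a constant multiple of $r^{-3/2}$. Hence \eqref{trans} and \eqref{shell} give
\begin{equation}\label{psidot}
\dot\psi\ge\tfrac32(1-2\delta)k_0\psi .
\end{equation}

The next lemma is the main step.

\begin{lemma}\label{lem-Theta}
For $t\in[0,T]$ we have $\Theta\ge0$ in the shell.
\end{lemma}

\begin{proof}
\emph{Step 1: the equation for $\Theta$.} Let $N\triangleq(D-r^3)G+3W$. From \eqref{basic} and \eqref{Theta},
\[
Z_r=3\phi r^2+\rho y(D-r^3),\qquad N_r=(D-r^3)\rho\alpha,\qquad
\dot Z=\dot\psi(D-r^3)-3k\phi r^3-3k_0\psi D .
\]
Therefore
\begin{equation}\label{flux}
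\Theta_r=\rho\cA,\qquad \cA\triangleq Z\alpha+yN,\qquad \cA_r=Z\alpha_r+(2Z_r-3\phi r^2)\alpha+y_rN .
\end{equation}
By \eqref{S} and \eqref{W},
\[
\dot\Theta=Z\alpha_r+\Big(\frac{2Z}r-3\phi r^2\Big)\alpha+ZS+\dot\psi N-3G(k\phi r^3+k_0\psi D)+\phi r^3(6k^2-3E).
\]
Set
\[
\omega\triangleq\frac{r^2}{Z^2},\qquad \beta\triangleq\frac{\psi D}Z,\qquad \zeta\triangleq1-\beta=\frac{\phi r^3}Z .
\]
The terms containing $\alpha$ and $\alpha_r$ in $\dot\Theta$ are exactly those in $\omega^{-1}(\omega\cA)_r$. Thus
\begin{equation}\label{Teq}
\dot\Theta=\omega^{-1}(\omega\cA)_r+Z\sigma,
\end{equation}
where
\begin{align*}
\sigma&\triangleq S-3G(\zeta k+\beta k_0)+6\zeta k^2-3\zeta E+\frac NZ\,Y,\\
Y&\triangleq\dot\psi-y_r-y\frac{\omega_r}\omega=\dot\psi-y_r+(4-6\beta)\frac yr+\frac{2\rho y^2(D-r^3)}Z .
\end{align*}

\emph{Step 2: the sign of the source.} We have $\Theta=Z(G-3\zeta\kappa)$. Let $\sigma_0$ be obtained from $\sigma$ by substituting $3\zeta\kappa$ for $G$, including in $S$ and $N$, while $W,k,\kappa,E$ and all other quantities are kept fixed. Then $|\sigma-\sigma_0|\le C_T|\Theta|$. We claim that $\sigma_0\ge0$.

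The substitution turns $N/Z$ into $3\chi\kappa$, with $\chi\triangleq r^3D/Z^2$. By \eqref{shell},
\[
|\chi-1|\le C\delta,\qquad |\beta-\psi|\le C\delta\psi,\qquad 0\le\beta\le3 .
\]
Write $\sigma_0=\sigma_1+\sigma_2+3\chi\kappa Y$, where $\sigma_2$ collects the terms containing $P$, $h$ or $E$. Using $k=\kappa-p$ and \eqref{shell}, we compute
\begin{align*}
\sigma_1&=(3\zeta\kappa-2k)^2+2k^2-9\zeta\kappa(\zeta k+\beta k_0)+6\zeta k^2\\
&=6\beta k^2-9\zeta\beta\kappa k_0-3(1-\beta)(1+3\beta)p\kappa+12\zeta p^2\\
&\ge-(3+C\delta)\psi\kappa k_0-3d\kappa-3K\kappa .
\end{align*}
Next, $4k-3\zeta\kappa-h\ge(1-5\delta)\kappa$ by \eqref{shell}, and $|E|\le CK\kappa$ by \eqref{E}. Hence
\[
\sigma_2=P(4k-3\zeta\kappa-h)+3h\zeta\kappa-3\zeta E\ge(1-5\delta)\rho\kappa-CK\kappa .
\]
Finally, \eqref{psi} gives
\[
-y_r+\frac{4y}r=-\frac\rho4+\frac32d+\frac72\frac{y_1}r .
\]
The last term of $Y$ is nonnegative because $r^3\le D$. Also $y/r\le3\delta k_0$ by \eqref{shell} and \eqref{y1}. Together with \eqref{psidot}, this yields
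\[
3\chi Y\ge\Big(\frac92-C\delta\Big)(\psi k_0+d)-\Big(\frac34+C\delta\Big)\rho+10\frac{y_1}r .
\]
Adding the three bounds, we obtain
\[
\frac{\sigma_0}\kappa\ge\Big(\frac32-C\delta\Big)(\psi k_0+d)+\Big(\frac14-C\delta\Big)\rho+10\frac{y_1}r-CK .
\]
For small $\delta$ and $\ve$ this is nonnegative, by \eqref{y1}.

\emph{Step 3: the maximum principle.} By \eqref{key1}, $r_1<L$, so $\phi=-1$ at $r=r_1$. There \eqref{shell} gives
\[
\Theta=ZG+3r^3\kappa\ge r^3k_0\big(3(1-\delta)-(1+2\delta)\big)>0 .
\]
Also $\Theta=0$ at $r=R$. Let $g=\Theta^-$ in the shell and $g=0$ elsewhere. Then $g$ is continuous, belongs to $H^1$, and vanishes at $t=0$ by Lemma \ref{lem-0}. By \eqref{flux}, \eqref{Teq} and Step 2, Lemma \ref{max} applies and gives $g=0$.
\end{proof}

\begin{lemma}\label{lem-thin}
On $[0,T]$ we have $V\ge3V_0/4$, $r_1^3\le(1+\delta/2)R^3$, and $\kappa\ge(1-\delta/2)k_0$ in the shell.
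\end{lemma}

\begin{proof}
For almost every $t$, $\cA(\cdot,t)$ is continuous and $\int_R^r\rho\cA\,ds=\Theta\ge0$ for $r\in(R,r_1]$. Since $\rho>0$ there, $\cA(R,t)\ge0$. At $r=R$ we have $Z=R^3$ and $N=3k_0D$, so this inequality reads
\[
V'\ge-3(1+\delta)\delta V_0\Big(\frac R{R_0}\Big)^{1/2}k_0=6(1+\delta)\delta V_0\frac d{dt}\Big(\frac R{R_0}\Big)^{1/2}.
\]
Hence $V\ge(1-7\delta)V_0\ge3V_0/4$.

Let $\ell\triangleq\log(r/R)$. By \eqref{basic} and Lemma \ref{lem-Theta}, $r\kappa_r\ge-3\beta\kappa\ge-6\psi\kappa$ in the shell. Since $\psi$ is increasing in $r$,
\begin{equation}\label{kl}
\kappa\ge k_0e^{-6\psi\ell}\ge k_0(1-6\psi\ell).
\end{equation}
Follow a particle which lies in the shell at time $t$. By \eqref{psidot}, $\dot\psi>0$ where $\psi=2$, so particles cannot enter the shell. Our particle therefore lies in it throughout $[0,t]$. Along its path,
\[
\dot\ell=k_0-\kappa+p\le6k_0\psi\ell+p,\qquad \ell(0)\le\ve,\qquad \int_0^tk_0\psi\,d\tau\le\int_0^t\dot\psi\,d\tau\le2 .
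\]
The mass $m$ is constant along the path and is at most $5R(t)^2$. Since $R'\le-V_0/2$, and hence $t\le L/V_0$, we get
\[
\int_0^tp\,d\tau\le\int_0^t\frac m{R^3}\,d\tau+Kt\le\frac m{V_0R(t)^2}+\frac{KL}{V_0}\le5\ve^2 .
\]
Gronwall's inequality gives $\ell\le2e^{12}\ve$. For $\ve$ small compared with $\delta$, this and \eqref{kl} prove the last two assertions.
\end{proof}

\section{A priori estimates (II): higher order estimates}\label{se4}

We show that the solution cannot break down while the cavity is open. The argument follows the one-dimensional theory \cite{ks} and its radial version \cite{ck}.

\begin{lemma}\label{lem-cont}
If $T^*<\infty$, then $\inf_{t<T^*}R(t)=0$.
\end{lemma}

\begin{proof}
Suppose that $R\ge R_*>0$ on $[0,T^*)$. In this proof $C$ may depend on $R_*$, $T^*$, $P$, $L$ and the data, and norms are taken over $\Omega$. Since $0\le P(\rho)\le C\rho$, the potential energy $\rho\int_1^\rho P(z)z^{-2}dz$ is bounded below. The energy identity thus gives
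\begin{equation}\label{en}
\sup_{t<T^*}\|\sqrt\rho u\|_{L^2}^2+\int_0^{T^*}\|\nabla u\|_{L^2}^2dt\le C .
\end{equation}
Along a particle outside the cavity, \eqref{basic}--\eqref{core} yield
\[
(\log\rho)^{\displaystyle\cdot}=G-P\le3k_0+\int_0^r\rho\alpha\,ds
=\Big(-3\log R+\int_0^r\rho v\,ds\Big)^{\displaystyle\cdot}-2\int_0^r\frac{\rho v^2}s\,ds .
\]
By \eqref{en} and conservation of mass, $\int_0^L\rho|v|\,ds\le C$. Hence $\rho\le C$, and then $G\in L^2(0,T^*;L^2)$.

Since $|k|\le|\nabla u|$ and $\|\nabla u\|_{L^2}=\|\div u\|_{L^2}\le\|G\|_{L^2}+C$, testing \eqref{S} with $G$ gives
\[
\frac12\frac d{dt}\|G\|_{L^2}^2+\|\sqrt\rho\alpha\|_{L^2}^2\le C(1+\|G\|_{L^\infty})(1+\|G\|_{L^2}^2).
\]
Moreover,
\[
\|G\|_{L^\infty}\le C\|G\|_{L^2}+\int_R^L\rho|\alpha|\,dr\le C\|G\|_{L^2}+C\|\sqrt\rho\alpha\|_{L^2}.
\]
Young's and Gronwall's inequalities show that $G\in L^\infty(0,T^*;L^2)\cap L^2(0,T^*;L^\infty)$. For radial fields $\|\nabla u\|_{L^\infty}\le C\|\div u\|_{L^\infty}$. Using also \eqref{core}, we conclude that
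\begin{equation}\label{lip}
\sup_{t<T^*}\big(\|\nabla u\|_{L^2}+\|u\|_{L^\infty}\big)+\int_0^{T^*}\|\nabla u\|_{L^\infty}^2dt\le C .
\end{equation}

Finally, differentiate $\dot\rho=\rho(G-P)$ in $r$ and use $G_r=\rho\alpha$. The function $z\triangleq\rho_r-\rho^2v$ then solves, in the sense of distributions,
\[
\dot z=(v_r+G-P-\rho P')(z+\rho^2v)-2\rho^2v(G-P).
\]
By \eqref{lip}, the velocity in this linear transport equation is in $L^1(0,T^*;W^{1,\infty})$, and its coefficient and source are in $L^1(0,T^*;L^\infty)$. Thus $\|z\|_{L^6}\le C$, and so $\|\rho\|_{W^{1,6}}\le C$. Together with \eqref{lip}, this contradicts \eqref{crit}.
\end{proof}

\section{Proofs of Theorems \ref{th1}--\ref{th3}}\label{se5}

\begin{proof}[Proof of Theorem \ref{th1}]
By Lemma \ref{lem-0}, \eqref{key2} holds at $t=0$. All quantities in \eqref{key1} are continuous, so Proposition \ref{pr} and a continuity argument show that \eqref{key1} holds on $[0,T^*)$. Hence
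\[
0<R(t)\le R_0-V_0t/2\qquad(t<T^*),
\]
which forces $T^*\le2R_0/V_0$. As $R$ is decreasing, Lemma \ref{lem-cont} gives $R(t)\to0$.

In the shell $m\le4r^2$, so $y\le1+\delta V_0(2R/R_0)^{1/2}$. Since $r_1-R\le\delta R$,
\[
2=\psi(r_1)\le\delta R\,\big(1+\delta V_0(2R/R_0)^{1/2}\big)\max_{[R,r_1]}\rho .
\]
Letting $t\to T^*$ and undoing the normalization \eqref{norm}, we obtain \eqref{blow}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Let $\ve$ be as in Theorem \ref{th1}. Choose a smooth $\eta:[0,\infty)\to[0,1]$ which vanishes exactly on $[0,1]$, equals $e^{-1/(z-1)}$ for $z$ slightly larger than $1$, and equals $1$ for $z\ge1+\ve/2$. Choose also $\xi\in C_c^\infty([0,\infty))$ with
\[
\xi=1\ \text{ on }[0,2],\qquad (z^3\xi)'\ge-\ve z^2/2 .
\]
Such a function is obtained by letting $z^3\xi$ return to zero with a small slope. Define
\begin{equation}\label{ex}
\begin{gathered}
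A_0\triangleq\frac{2(2\mu+\lambda)}{\ve^2\min\rho^*},\qquad
\rho_0^R\triangleq\eta\Big(\frac rR\Big)\rho^*,\qquad
w^R\triangleq\frac{x}{(2\mu+\lambda)r^3}\int_0^rP(\rho_0^R)s^2ds,\\
u_0^R\triangleq u^*-\frac{A_0}{R^2}\,\xi\Big(\frac rR\Big)x+\xi\Big(\frac rR\Big)(w^R-u^*).
\end{gathered}
\end{equation}
These data are smooth and agree with $(\rho^*,u^*)$ for $r\ge CR$. They have $R_0=R$ and $V_0=A_0/R$, so \eqref{h1} holds for small $R$.

For $r\le2R$,
\[
(2\mu+\lambda)\div u_0^R-P(\rho_0^R)=-3(2\mu+\lambda)A_0/R^2
\]
is constant. This gives \eqref{h3}. It also gives \eqref{comp}, because $\rho_0^R\ge\min\rho^*$ for $r\ge2R$.

Since $|w^R|+|u^*|\le Cr$ and $|\nabla w^R|+|\nabla u^*|\le C$, the last term of $u_0^R$ has a gradient bounded independently of $R$. Hence $\div u_0^R\le\ve A_0/(2R^2)+C$, and \eqref{h2} holds for small $R$. Theorem \ref{th1} now gives blow-up at a time $T^*\le2R^2/A_0$.

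The last term of $u_0^R$ is $O(R^{3/2})$ in $H^1$. The middle term has the form $R^{-1}U(x/R)$ for a fixed $U\in C_c^\infty(\mathbb R^3)$, so its $H^s$-norm is $O(R^{1/2-s})$. This proves \eqref{small}. If $\rho^*$ is constant and $u^*=0$, the kinetic energy is $O(R)$ and the potential energy is $O(R^3)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Use \eqref{ex} with $P=a\rho^\gamma$, $u^*=0$, and the constant $\rho^*=\bar\rho+O(R^3)$ for which $\rho_0^R$ has mean value $\bar\rho$. Every positive power of $\eta$ is smooth, so $P(\rho_0^R)$ and $u_0^R$ are smooth. The estimates in the preceding proof are uniform in $R$, and they give the stated bounds on the data.

Fix any $\rho_1>\bar\rho+1$. Let $\tilde P$ equal $a\rho^\gamma$ on $[0,\rho_1]$, and continue it by its tangent line for $\rho>\rho_1$. Then $\tilde P$ satisfies \eqref{press}, and $\tilde P(\rho_0^R)=P(\rho_0^R)$. The constant $\ve$ does not depend on the pressure law, and $V_0\to\infty$ as $R\to0$. Hence, for all sufficiently small $R$, the same data satisfy the hypotheses of Theorem \ref{th1} for $\tilde P$.

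The maximum of the corresponding density therefore reaches $\rho_1$ for the first time at some $t\le2R^2/A_0$. Up to that time the solution also solves the system with pressure $a\rho^\gamma$, and by uniqueness it is the strong solution of that system. Since $\rho_1$ is arbitrary, the theorem follows.
\end{proof}

\appendix
\section{Some basic lemmas}\label{app}

The first lemma is the local existence theorem and continuation criterion of Cho, Choe and Kim \cite{cck}.

\begin{lemma}\label{local}
Let $P\in C^1[0,\infty)$, $0\le\rho_0\in W^{1,6}(\Omega)$ and $u_0\in H^1_0(\Omega)\cap H^2(\Omega)$, and assume \eqref{comp}. The compressible Navier--Stokes system with $u|_{\partial\Omega}=0$ has a unique strong solution on a maximal interval $[0,T^*)$. For every $T<T^*$,
\begin{gather*}
\rho\in C([0,T];W^{1,6}),\qquad \rho_t\in C([0,T];L^6),\qquad u\in C([0,T];H^1_0\cap H^2)\cap L^2(0,T;W^{2,6}),\\
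u_t\in L^2(0,T;H^1_0),\qquad \sqrt\rho u_t\in L^\infty(0,T;L^2).
\end{gather*}
If $T^*<\infty$, then
\begin{equation}\label{crit}
\limsup_{t\to T^*}\big(\|\rho(\cdot,t)\|_{W^{1,6}}+\|\nabla u(\cdot,t)\|_{L^2}\big)=\infty .
\end{equation}
\end{lemma}

The second is a weak maximum principle which allows the density to vanish. Here $\rho$ and $v$ are as in Section \ref{se2}.

\begin{lemma}\label{max}
Let $g\ge0$ be continuous and of class $H^1$ on $[0,L]\times[0,T]$, with $g(\cdot,0)=0$. On a region containing the support of $g$, let $\cA,\cA_r\in L^2$, and let $\omega$ be Lipschitz, positive for $r>0$, and such that $|\dot\omega|\le C_T\omega$. Suppose that $\omega\cA g=0$ at $r=0$, that $\omega\cA g\ge0$ at $r=L$, and that almost everywhere on $\{g>0\}$
\[
g_r=-\rho\cA,\qquad \dot g\le-\omega^{-1}(\omega\cA)_r+C_Tg .
\]
Then $g=0$.
\end{lemma}

\begin{proof}
The function $v$ vanishes at $r=0$ and $r=L$, and $v_r$ is bounded. Integration by parts gives
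\begin{align*}
\frac12\frac d{dt}\int_0^L\omega g^2dr&=\int_0^L\Big(\omega g\dot g+\frac12(\dot\omega-\omega v_r)g^2\Big)dr\\
&\le-\int_{\{g>0\}}\omega\rho\cA^2dr+C_T\int_0^L\omega g^2dr .
\end{align*}
The conclusion follows from Gronwall's inequality.
\end{proof}

\begin{thebibliography}{99}
\bibitem{bcg} T. Buckmaster, G. Cao-Labora, and J. G\'omez-Serrano, Smooth imploding solutions for 3D compressible fluids, \textit{Forum Math. Pi}, \textbf{13}, e6, (2025).
\bibitem{cl} G.C. Cai and J. Li, Existence and exponential growth of global classical solutions to the compressible Navier-Stokes equations with slip boundary conditions in 3D bounded domains, arXiv:2102.06348.
\bibitem{cgss} G. Cao-Labora, J. G\'omez-Serrano, J. Shi, and G. Staffilani, Non-radial implosion for compressible Euler and Navier-Stokes in $\mathbb T^3$ and $\mathbb R^3$, arXiv:2310.05325.
\bibitem{clz} G.-Q. Chen, L. Liu, and S. Zhu, Development of implosions of solutions to the three-dimensional degenerate compressible Navier-Stokes equations, arXiv:2603.10141.
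\bibitem{chs} Y. Chen, B. Huang, and X. Shi, Global strong solutions to the compressible magnetohydrodynamic equations with slip boundary conditions in 3D bounded domains, arXiv preprint, (2021).
\bibitem{cck} Y. Cho, H.J. Choe, and H. Kim, Unique solvability of the initial boundary value problems for compressible viscous fluids, \textit{J. Math. Pures Appl.}, \textbf{83}, 243-275, (2004).
\bibitem{ck} H.J. Choe and H. Kim, Global existence of the radially symmetric solutions of the Navier-Stokes equations for the isentropic compressible fluids, \textit{Math. Methods Appl. Sci.}, \textbf{28}, 1-28, (2005).
\bibitem{cdnp} P. Constantin, T.D. Drivas, H.Q. Nguyen, and F. Pasqualotto, Compressible fluids and active potentials, \textit{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, \textbf{37}, 145-180, (2020).
\bibitem{fl} X. Fan and J. Li, Global classical solutions to compressible Navier-Stokes systems with vacuum under non-slip boundary conditions, arXiv:2112.13708.
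\bibitem{h92} D. Hoff, Spherically symmetric solutions of the Navier-Stokes equations for compressible, isothermal flow with large, discontinuous initial data, \textit{Indiana Univ. Math. J.}, \textbf{41}, 1225-1302, (1992).
\bibitem{h95} D. Hoff, Global solutions of the Navier-Stokes equations for multidimensional compressible flow with discontinuous initial data, \textit{J. Differ. Eqs.}, \textbf{120}, 215-254, (1995).
\bibitem{hlx} X.D. Huang, J. Li, and Z.P. Xin, Global well-posedness of classical solutions with large oscillations and vacuum to the three-dimensional isentropic compressible Navier-Stokes equations, \textit{Comm. Pure Appl. Math.}, \textbf{65}, 549-585, (2012).
\bibitem{hun} C. Hunter, On the collapse of an empty cavity in water, \textit{J. Fluid Mech.}, \textbf{8}, 241-263, (1960).
\bibitem{jz} S. Jiang and P. Zhang, On spherically symmetric solutions of the compressible isentropic Navier-Stokes equations, \textit{Comm. Math. Phys.}, \textbf{215}, 559-581, (2001).
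\bibitem{ks} A.V. Kazhikhov and V.V. Shelukhin, Unique global solution with respect to time of initial-boundary value problems for one-dimensional equations of a viscous gas, \textit{J. Appl. Math. Mech.}, \textbf{41}, 273-282, (1977).
\bibitem{lxz} H. Li, X. Xu, and J. Zhang, Global classical solutions to 3D compressible magnetohydrodynamic equations with large oscillations and vacuum, \textit{SIAM J. Math. Anal.}, \textbf{45}, 1356-1387, (2013).
\bibitem{mrrs} F. Merle, P. Rapha\"el, I. Rodnianski, and J. Szeftel, On the implosion of a compressible fluid II: singularity formation, \textit{Ann. of Math.}, \textbf{196}, 779-889, (2022).
\bibitem{swwz} F. Shao, D. Wei, S. Wang, and Z. Zhang, Blow-up of the 3-D compressible Navier-Stokes equations for monatomic gases, arXiv:2501.15701.
\bibitem{swz} Y. Sun, C. Wang, and Z. Zhang, A Beale-Kato-Majda blow-up criterion for the 3-D compressible Navier-Stokes equations, \textit{J. Math. Pures Appl.}, \textbf{95}, 36-47, (2011).
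\bibitem{xin} Z.P. Xin, Blowup of smooth solutions to the compressible Navier-Stokes equation with compact density, \textit{Comm. Pure Appl. Math.}, \textbf{51}, 229-240, (1998).
\bibitem{xy} Z.P. Xin and W. Yan, On blowup of classical solutions to the compressible Navier-Stokes equations, \textit{Comm. Math. Phys.}, \textbf{321}, 529-541, (2013).
\bibitem{xz} L. Xu and X. Zhong, Global well-posedness for the compressible Navier-Stokes equations in 3D bounded domains under a new smallness condition, arXiv:2610.23091.
\bibitem{zab} E.I. Zababakhin, The collapse of bubbles in a viscous liquid, \textit{J. Appl. Math. Mech.}, \textbf{24}, 1714-1717, (1960).
\end{thebibliography}
\end{document}
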